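\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}\newcommand{\U}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}\newcommand{\fL}{\mathfrak{L}}
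\newcommand{\fo}{\mathfrak{o}}\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\res}{\mathrm{res}}
\newcommand{\ov}{\overline}

\begin{document}
\title{New Components in the Reduction of\\ Shimura Varieties of Deep Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coleman--McMurdy and Tsushima found the curves $a^p-a=s^2$ and $a^p-a=t^{p+1}$ in the stable reductions of $X_0(p^3)$ and $X_0(p^4)$. We prove that higher-dimensional components of the same kind occur in every basic local Shimura variety, at every prime, near the CM points of every elliptic torus, including the wildly ramified ones. We also prove that they account for all of the cohomology belonging to regular elliptic characters of large depth. For compact Shimura varieties of Hodge type they carry an explicit positive proportion of the cohomology. This proportion tends to $1$ if the group is anisotropic modulo its center at $p$.
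\end{abstract}

\section{Introduction}
Let $p$ be a prime. The stable reduction of a modular curve of $p$-power level consists of Igusa curves and of components over the supersingular points. The latter are the hard ones to find. Coleman and McMurdy \cite{CM} found copies of $a^p-a=s^2$ in $X_0(p^3)$. Tsushima \cite{Ts} found copies of $a^p-a=t^{p+1}$ in $X_0(p^4)$, and a genus count confirms that none is missing. For odd $p$, Weinstein \cite{We} treated all levels and showed that the new components gather around CM points.

In higher dimension one looks for affinoids with good reduction, and there are two questions. Near which CM points do they exist? Do they exhaust the cohomology? For Lubin--Tate spaces, affinoids have been constructed by Yoshida \cite{Yo}, Boyarchenko--Weinstein \cite{BW}, Imai--Tsushima \cite{IT}, Tokimoto \cite{To} and Onishi \cite{On}, among others. The wild case treated in \cite{IT} is that of simple supercuspidal representations. For general groups, Takaya \cite{Ta1,Ta2} constructed affinoids around unramified CM points and computed their contribution to the middle cohomology.

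In this paper we answer both questions for regular elliptic characters of large depth, with no condition on the group, the torus or the prime. Let $\{Y_m\}$ be a basic local Shimura tower of dimension $d\geq1$ for a reductive group $G/\Q_p$, or a compact Shimura tower of Hodge type (see subsection 2.2). The level of $Y_m$ is the principal congruence subgroup $K_m$. A linear form $\lambda$ on the Lie algebra of $G$ defines a character
$$\chi_{\lambda,m}(k)=\psi(p^{-2m}\lambda(\log k))$$
of $K_m/K_{2m-1}$, and the cohomology of $Y_{2m-1}$ is the direct sum of its isotypic parts for these characters. Suppose that the stabilizer of $\lambda$ is an elliptic maximal torus and that $m$ is large. We construct disjoint affinoids $Z\subset Y_m$ with good reduction $\ov Z\simeq\mathbb{A}^d$, and rank one sheaves $\ov L$ on $\ov Z$, such that
$$H^d_c(Y_{2m-1})^{\chi_{\lambda,m}}\simeq\bigoplus_Z H^d(\ov Z,\ov L),\qquad
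H^i_c(Y_{2m-1})^{\chi_{\lambda,m}}=0\quad(i\neq d),$$
with integral $\ell$-adic coefficients. This is Theorem \ref{main}. For odd $p$, the affinoids over $Z$ at level $\ker\chi_{\lambda,m}$ reduce to
\begin{equation}\label{eqn}
a^p-a=\sum_{i,j,k}c_{ijk}z_iz_j^{p^k}+\sum_ic_iz_i .
\end{equation}
The two curves above are of this form. Only finitely many varieties occur as $m$ grows.

The analogue of the genus count is Corollary \ref{genus}. In a compact Shimura variety the proportion of the cohomology carried by these affinoids tends to the measure of the set of elliptic $\lambda$. This measure is $1$, for example, for the Shimura varieties uniformized by Drinfeld's coverings. For Drinfeld's tower of prime degree $n$, including $n=p$, the theorem covers all but finitely many representations of the division algebra up to twist (Corollary \ref{drin}).

We do not obtain a semistable model in higher dimension. Also, the works cited above reach small depth and compute the group actions on their reductions, which we do not do.

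The proof has three steps. In Section 3 we foliate $Y_m$ by polydiscs. The sheaf attached to $\chi_{\lambda,m}$ is acyclic on each polydisc, unless the Hodge--Tate period is close to a zero of the vector field $\lambda$. This step applies to every $\lambda$. In Section 4 we study quadratic forms on Banach--Colmez spaces. We diagonalize them up to isogeny, which reduces the construction of affinoids to dimension one and makes the ramification of the torus irrelevant. In Section 5 we show that a neighborhood of a CM point, magnified by $p^{-m}$, is isomorphic to such a quadratic model.

Several ideas come from elsewhere. Components at the critical points of a phase appear in the work of Coleman--McCallum on Fermat curves \cite{CW}. The characters $\chi_{\lambda,m}$ are those of Howe's orbit method \cite{Ho}. Ivanov--Weinstein \cite{IW} related the singularities at infinite level to special points, and our magnification resembles the deformation to the normal cone in \cite[IV.4]{FS}. Quadratic sheaves on unipotent groups are studied in \cite{BD}, and Fourier duality for Banach--Colmez spaces in \cite{AL}.

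\begin{notation}
All spaces are over $C=\mathbb{C}_p$. Let $\ell\neq p$ and $\fo=W(\ov{\mathbb F}_\ell)$. Fix an injective character $\psi:\Q_p/\Z_p\to\fo^\times$. Coefficients are $\fo/\ell^r$ until subsection 5.2. We use the \'etale cohomology of \cite{Hu,S2}. A \emph{rank one sheaf} is a rank one local system with monodromy in $\mu_{p^\infty}$. It has \emph{good reduction} on an affinoid $Z$ if it lifts such a sheaf on the reduction $\ov Z$. When $\ov Z$ is smooth, the two sheaves have the same cohomology.

Fix $G\subset \mathrm{GL}_N$, with Lie algebra $\g$. Put
$$\g_0=\g\cap M_N(\Z_p),\quad K_m=G(\Q_p)\cap(1+p^mM_N(\Z_p)),\quad\fL=\mathrm{Hom}(\g_0,p\Z_p).$$
For $m\geq2$, the characters of $K_m/K_{2m-1}$ are the $\chi_{\lambda,m}$ with $\lambda\in\fL/p^{m-1}\fL$. We extend each $\lambda$ to a linear map $M_N(\Z_p)\to p\Z_p$. We call $\lambda$ \emph{regular elliptic} if its stabilizer in $G$ is an elliptic maximal torus.
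\end{notation}

\section{Preliminaries}
\subsection{Period rings}
We argue locally in the v-topology, on a strictly totally disconnected perfectoid space $S=\mathrm{Spa}(R,R^+)$ over $C$. We recall the curve $X_S$ from \cite[Sections 5 and 8]{KL} and \cite[Chapter II]{FS}. Normalize the spectral norm of $R^\flat$ by $|p^\flat|=1/p$. For an interval $J$, let $B_J$ be the completion of $W(R^{\flat\circ})[1/p[p^\flat]]$ for the norms $|\sum[x_i]p^i|_t=\max p^{-i}|x_i|^t$, $t\in J$. Put $s=2/3$ and
$$\cA=B_{[s,ps]}\ \subset\ \cA'=B_{[s,s]}\times B_{[ps,ps]} .$$
The inclusion is isometric for the maximum norms $\|\cdot\|$. Pullback in $S$ does not increase norms. We write $O(\delta)$ for an element of norm at most $c\delta$, with $c$ independent of $S$ and $m$.

The element $\xi=p-[p^\flat]$ defines the divisor $\infty$, and is a unit of $\cA'$. The map $\theta:\cA\to\cA/\xi=R$ sends the unit ball onto $R^\circ$. The $\xi$-adic completion of $\cA$ is $B^+=B^+_{\rm dR}(R)$, which contains $\ov\Q_p$. Let $\cK\subset\cA'$ be the kernel of $\Delta(f_1,f_2)=f_1-\varphi(f_2)$. It is a closed subalgebra, and
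$$\cK\cap\cA=C^0(|S|,\Q_p),\qquad \cK\cap\xi^{-1}\cA=H^0(X_S,\cO(\infty))=:\U(S).$$
Put $B_e=\cK\cap\cA[1/\xi]$.

\begin{lemma}\label{split}
Every $f\in\cA'$ is a sum of an element of $\cK$ and an element of $\cA$, both of norm at most $\|f\|$. Hence, if $w'\in\cK$ is within $\delta$ of an element of $f+\cA$, it is within $\delta$ of some $w\in\cK\cap(f+\cA)$. This $w$ is unique up to a $\Q_p$-valued function of norm at most $\delta$.
\end{lemma}
\begin{proof}
It suffices to solve $\Delta\alpha=f_0$ with $\alpha\in\cA$ and $\|\alpha\|\leq|f_0|_s$, for $f_0\in B_{[s,s]}$. By iteration it suffices to do so with an error of norm at most $|f_0|_s/p$, and we may take $f_0=[x]p^i$. Solve $z-z^p=x$ in $R^\flat$, taking $z=\sum_{j\geq0}x^{p^j}$ if $|x|<1$. Then $|z|$ and $|z|^p$ are at most $|x|$. So $\alpha=[z]p^i$ has norm at most $|f_0|_s$. The element $[z]-[z^p]-[x]$ is divisible by $p$, and its Teichm\"uller coefficients are bounded by $|x|$. This bounds the error.
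\end{proof}

The map $\res:\U\to\Ga$, $w\mapsto\theta(\xi w)$, is a $\Q_p$-torsor. Up to a constant it is the logarithm on the universal cover of $\mu_{p^\infty}$. Through $\psi$ it defines a rank one sheaf $\cL$ on $\Ga$, which is nontrivial on all discs of radius at least some $\rho_0$. We write $\cL(f)$ for its pullback by a function $f$.

\subsection{Modifications of bundles}
Let $\mu$ be a noncentral minuscule cocharacter of $G_{\ov\Q_p}$. Let $\n$ and $\n^-$ be its weight spaces in $\g_{\ov\Q_p}$ of weights $1$ and $-1$. They are abelian, of dimension $d$. Let $P,P^-$ be the parabolic subgroups with these nilradicals, and put $\Fl=G/P$.

Let $y:\cE_1\dashrightarrow\cE$ be a modification at $\infty$ of the trivial $G$-bundle on $X_S$. It has \emph{type $\mu$} if locally there is $k\in G(B^+)$ such that $yk\mu(\xi)^{-1}$ is an isomorphism at $\infty$. We call $k$ a \emph{frame} of $y$. The Hodge--Tate period of $y$ is $\pi(y)=\theta(k)P\in\Fl$, and the frames are exactly the lifts of $\pi(y)$. Put $\n_y=\Ad(\theta(k))\n$.

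We consider two kinds of towers $Y_m=Y_\infty/K_m$ of smooth rigid spaces. In both, $Y_\infty$ classifies the modifications of type $\mu$ to a given $G$-bundle $\cE$ over a v-stack $I$, for the appropriate sign of $\mu$.
\begin{itemize}
\item \emph{The local case.} Here $I$ is a point, $\cE=\cE_b$ is basic, and $Y_\infty=M_\infty$ is the local Shimura variety \cite[Lectures 23 and 24]{SW2}. The map $\pi$ is a $G_b(\Q_p)$-torsor over the basic locus of $\Fl$, which is open.
\item \emph{The global case.} Here $Y_m$ is a proper Shimura variety of Hodge type with a fixed neat level away from $p$, and $I$ is the Igusa stack \cite{D1}. We take as given the uniformization of the basic locus: it is a nonempty finite disjoint union of quotients $\Xi\backslash M_\infty$ by discrete torsion-free subgroups $\Xi\subset G_b(\Q_p)$, compatibly with $\pi$ and $G(\Q_p)$. See \cite[Theorem 6.36]{RZ} and \cite[Section 4.4]{D2}.
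\end{itemize}
Let $L=L_{\lambda,m}$ be the rank one sheaf on $Y_m$ whose cohomology is the $\chi_{\lambda,m}$-isotypic part of that of $Y_{2m-1}$.

Fix an integer $e\geq\max(N,3)$ exceeding all weights of $\mu$ on $M_N$. Let $x\in\g\otimes B^+$ satisfy $x^e=0$, and let $\tilde x\in\g\otimes\cA$ be congruent to $x$ modulo $\xi^{3e}$. The modification of $\cE_1$ by $\exp(x/\xi)$ has the set of trivializations
$$\cT(x)=G(B_e)\cap\exp(x/\xi)G(B^+).$$
If nonempty, it is a torsor under $C^0(|S|,G(\Q_p))$.

\begin{lemma}\label{triv}
There is $\delta_0>0$, independent of $S$, with the following properties.
\\1. If $\|\tilde x\|\leq\delta_0$, there is $g\in\cT(x)$ with $g=1+O(\|\tilde x\|)$.
\\2. Let $g\in\cT(x)$, and suppose that $\|g-1\|,\|\tilde x/\xi\|\leq\delta\leq\delta_0$. There is $\alpha\in M_N(\cA)$ with $\|\alpha\|\leq\delta$ such that $\exp(-x/\xi)g\equiv\exp\alpha\pmod{\xi^e}$ and
\begin{equation}\label{bch}
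\log g=\tilde x/\xi+\alpha+\tfrac12[\tilde x/\xi,\alpha]+O(\delta^3).
\end{equation}
\end{lemma}
\begin{proof}
Put $\gamma=\sum_{j<e}(\tilde x/\xi)^j/j!$. Then $\exp(-x/\xi)\gamma\in1+\xi^eM_N(B^+)$. The map $\alpha'\mapsto\Delta(\gamma\alpha')$ on $M_N(\cA)$ differs from $\Delta$ by a map of norm less than $1$. By Lemma \ref{split} and iteration, there is $\alpha'$ with $\|\alpha'\|\leq\|\gamma-1\|$ such that $g_1=\gamma(1+\alpha')$ has entries in $\cK$. Its determinant has no pole at $\infty$ and is close to $1$. Hence $g_1\in\mathrm{GL}_N(B_e)\cap\exp(x/\xi)\mathrm{GL}_N(B^+)$.

The variety $G\backslash\mathrm{GL}_N$ is affine. The image of $g_1$ in it has no pole, so it is a continuous map $|S|\to(G\backslash\mathrm{GL}_N)(\Q_p)$, within $O(\|\tilde x\|)$ of the base point. A local analytic section lifts it to $k_1:|S|\to\mathrm{GL}_N(\Q_p)$ with $k_1=1+O(\|\tilde x\|)$. Then $g=g_1k_1^{-1}$ proves 1.

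In 2, the matrix $\gamma^{-1}g$ has entries in $\cA[1/\xi]$ and has no pole. Take $\alpha=\log(\gamma^{-1}g)$. Since $\gamma=\exp(\tilde x/\xi)+O(\delta^3)$ in $M_N(\cA')$, the Campbell--Hausdorff formula gives (\ref{bch}).
\end{proof}

\subsection{Gaussian sheaves}
The \emph{polarization} of a rank one sheaf $F$ on a commutative group is $F(z+z')\otimes F(z)^{-1}\otimes F(z')^{-1}$. We call $F$ \emph{multiplicative} if its polarization is trivial.

\begin{lemma}\label{char}
Let $H$ be a commutative group over a geometric point, whose underlying space is an affine space or a closed or open polydisc, possibly perfectoid. Let $F$ be nontrivial and multiplicative. Then $R\Gamma_c(H,F)=0$. For a closed polydisc we also have $R\Gamma(H,F)=0$.
\end{lemma}
\begin{proof}
Let $E$ be one of the cohomology groups. Base change and the automorphism $(z,z')\mapsto(z,z+z')$ show that the constant sheaf $E$ on $H$ is isomorphic to $E\otimes F$. Since $\zeta-1$ is a unit for $1\neq\zeta\in\mu_{p^\infty}$, we get $E=0$.
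\end{proof}

Call a polynomial in characteristic $p$ \emph{reduced} if none of its monomials is a $p$-th power. In particular it has no constant term. Over an algebraically closed field, every polynomial is congruent to a unique reduced one modulo polynomials of the form $f^p-f$.

\begin{lemma}\label{mono}
Let $F$ be a rank one sheaf on a closed polydisc over a complete algebraically closed field of characteristic $p$. There are finitely many nonconstant monomials such that, on any concentric closed subpolydisc, $F$ is trivial if and only if they all have norm $<1$, and $F$ has good reduction if they all have norm $\leq1$.
\end{lemma}
\begin{proof}
By Artin--Schreier--Witt theory, $F$ is given by a Witt vector of functions of finite length. Functions of norm $<1$ give trivial torsors. Working one coordinate at a time, we may take the vector to be $\sum V^j[f_j]$, where $V$ is the Verschiebung and the $f_j$ are reduced polynomials. We take the monomials of the $f_j$. The two sufficiency statements are clear. Conversely, let $f_0=f^p-f$ have norm $\geq1$. If the norm is $>1$, the terms of $f_0$ of maximal norm form a $p$-th power. If it is $1$, the same holds for the terms of top degree of the reduction. Both are impossible. So if $F$ is trivial then $f_0$ has norm $<1$, and we repeat the argument with $f_1,f_2,\dots$.
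\end{proof}

\begin{definition}
A rank one sheaf on $\Ga$ over $\ov{\mathbb F}_p$ is \emph{Gaussian} if its polarization is nontrivial and bimultiplicative. A rank one sheaf on $\Ga^d$ is \emph{Gaussian} if its pullback by some isogeny $\Ga^d\to\Ga^d$ is an exterior product of $d$ Gaussian sheaves.
\end{definition}

\begin{lemma}\label{gauss}
Let $F$ be Gaussian on $\Ga^d$.
\\1. We have $H^i_c(\Ga^d,F)=H^i(\Ga^d,F)$. This module is zero for $i\neq d$, and is free and nonzero for $i=d$.
\\2. If $p$ is odd, $F$ is defined by an equation (\ref{eqn}). If $p=2$, its order divides $4$.
\end{lemma}
\begin{proof}
A nontrivial rank one sheaf on $\Ga$ is wildly ramified at infinity. So its cohomology, with or without supports, is the same free module in degree $1$. The cohomology of $F$ is a direct summand of a tensor product of such modules, because the kernel of the isogeny is a $p$-group. This proves 1 except for the nonvanishing.

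For a nontrivial bimultiplicative sheaf on $\Ga^2$, the set of $z'$ for which it is trivial on $\Ga\times\{z'\}$ is a proper constructible subgroup, hence finite. Push $F(z+z')\otimes F(z)^{-1}$ forward, with compact supports, to the variable $z'$. By Lemma \ref{char}, applied after the isogeny, the result has finite support. Its stalk at $0$ is nonzero. Hence $R\Gamma_c(F)\otimes R\Gamma_c(F^{-1})\neq0$.

The third difference of $F$ is a sheaf on $(\Ga^d)^3$. It becomes trivial after the isogeny, so it is given by a character of the cube of the kernel. It is trivial on the three axes, so it is trivial. Thus the polarization $\mathcal B$ of $F$ is bimultiplicative, and $\mathcal B^p$ is trivial. The relation $F(pz)\simeq F(z)^p\otimes\mathcal B(z,z)^{p(p-1)/2}$ bounds the order of $F$ by $p$, or by $4$ if $p=2$. For odd $p$, write $F$ as $a^p-a=q(z)$ with $q$ reduced. The third difference of $q$ is reduced, hence zero. Distinct monomials of $q$ contribute distinct monomials to it. By Lucas' theorem, the exponents of each monomial of $q$ have total $p$-adic digit sum at most $2$.
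\end{proof}

\section{Localization of the cohomology}
In this section $\lambda\in\fL$ is arbitrary, and all constants depend only on $G\subset\mathrm{GL}_N$ and $\mu$.

\subsection{A foliation of $Y_m$ by polydiscs}
Choose a surjection $S_0\to\Fl$ from a strictly totally disconnected space. Over $S_0$ choose a frame $k_0$, a basis $\ov e_1,\dots,\ov e_d$ of $\n_y\cap M_N(\cO^+)$, lifts $e_i\in\Ad(k_0)(\n\otimes B^+)$, and elements $\tilde e_i\in\g\otimes\cA$ congruent to $e_i$ modulo $\xi^{3e}$. Every $y$ acquires these data locally. Call a frame $k$ \emph{bounded} if $k$ and $k^{-1}$ are congruent modulo $\xi^e$ to matrices over $\cA$ of norm at most a fixed constant, chosen so that $k_0$ is bounded.

Let $\Fl'$ be the flag variety of modifications $\cE'\dashrightarrow\cE$ of type $\mu$ with arbitrary source. A frame $k$ of $y$ gives a chart $\n_y\to\Fl'$. It sends $\ov x$ to the lattice $y\exp(x/\xi)$, where $x=\Ad(k)u$ lifts $\ov x$ and $u\in\n\otimes B^+$. Indeed
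\begin{equation}\label{cell}
y\exp(x/\xi)\,k\mu(\xi)^{-1}=yk\mu(\xi)^{-1}\exp(u),
\end{equation}
so in the trivialization $yk\mu(\xi)^{-1}$ of $\cE$ at $\infty$, this chart is the big cell of $G/P^-$.

\begin{lemma}\label{frame}
The coordinates given by two bounded frames satisfy $\ov x=\ov x'+O(|\ov x'|^2)$ on a ball of uniform radius.
\end{lemma}
\begin{proof}
The trivializations differ by $q=\mu(\xi)k^{-1}k'\mu(\xi)^{-1}\in G(B^+)$. Each weight block of $q$ is a block of $k^{-1}k'$ multiplied by $\xi^i$ with $|i|<e$. Since $\xi$ is a unit of $\cA'$, the matrices $\theta(q)^{\pm1}$ are uniformly bounded. The element $\theta(q)\in P^-$ has the same Levi component as $\theta(k^{-1}k')\in P$. So it fixes the origin of the big cell, with derivative $\Ad(\theta(k^{-1}k'))|_\n$.
\end{proof}

Fix a large constant $c_0$. Let $B_y\subset\Fl'$ be the closed polydisc $\ov x\in p^{m+c_0}M_N(\cO^+)$. For large $m$ it is independent of the bounded frame. A point $\ov x=\sum u_i\ov e_i$ of $B_y$ has lifts $x=\sum\tilde u_ie_i$ and $\tilde x=\sum\tilde u_i\tilde e_i$ with $\|\tilde u_i\|\leq p^{-m-c_0}$. By Lemma \ref{triv} and the choice of $c_0$, we have $\|\tilde x/\xi\|\leq p^{-m}$, and
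\begin{equation}\label{tors}
\{g\in\cT(x):\|g-1\|\leq p^{-m}\}
\end{equation}
is a $K_m$-torsor. We obtain a map $B_y\to Y_m$, $\ov x\mapsto ygK_m$. The polydisc and the map depend only on $yK_m$.

Put $y'=yg$ and $h=\exp(-x/\xi)g$. By (\ref{cell}) and Lemma \ref{triv}.2, $h^{-1}k_0$ is a bounded frame of $y'$, and
\begin{equation}\label{move}
\pi(y')=\theta(h)^{-1}\pi(y),\qquad\theta(h)\in1+p^{m-1}M_N(R^+).
\end{equation}
The chart of this frame is a translate of the chart of $k_0$. Hence $B_{y'}=B_y$, with the same map to $Y_m$. So the $B_y$ glue to a groupoid $p_1,p_2:\mathbf R\rightrightarrows Y_m$, whose two projections are locally bundles of closed polydiscs. Call an open subset $U\subset Y_m$ \emph{saturated} if $p_2(p_1^{-1}U)=U$. The saturation of a quasi-compact open subset is quasi-compact and open.

\subsection{Vanishing away from the critical locus}
Let $\Fl(\lambda,j)\subset\Fl$ be defined by $|\lambda(\ov e_i)|\leq|p^j|$ for all $i$. For $j<m$ it is $K_m$-stable, and by (\ref{move}) it defines a saturated open subset $Y_m(\lambda,j)\subset Y_m$.

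\begin{theorem}\label{loc}
There are constants $m_1,c_1$ such that, for all $m\geq m_1$, $j\leq m-c_1$, $\lambda\in\fL$ and all saturated open $U\subset Y_m$,
$$R\Gamma_c(U\cap Y_m(\lambda,j),L)\xrightarrow{\ \sim\ }R\Gamma_c(U,L).$$
\end{theorem}
\begin{proof}
Let $g$ belong to (\ref{tors}). By (\ref{bch}), $\log g-\tilde x/\xi-\alpha$ has norm at most $p^{1-2m}$. Since $\lambda$ has norm at most $1/p$, Lemma \ref{split} shows that $p^{-2m}\lambda(\log g)\in\cK$ is within $1$ of an element $w\in\U$ of residue $p^{-2m}\lambda(\ov x)$. This $w$ is unique modulo $\Z_p$. Replacing $g$ by $gk$ with $k\in K_m$ adds $p^{-2m}\lambda(\log k)$ to it. Therefore the pullback of $L$ to $B_y$ is $\cL(p^{-2m}\lambda(\ov x))$.

Let $Y'\subset Y_m$ be the saturated open subset where $|\lambda(\ov e_i)|\geq|p^j|$ for some $i$. Over a geometric point of $Y'$, the linear function $p^{-2m}\lambda$ maps $B_y$ onto a disc of radius at least $p^{c_1-c_0}$. Choose $c_1$ so that this exceeds $\rho_0$. Lemma \ref{char} and base change for qcqs maps \cite[Proposition 17.6]{S2} give $Rp_{1*}p_2^*L=0$ on $Y'$.

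Let $U'\subset Y'$ be saturated and open. The identity section makes $R\Gamma(U',L)$ a retract of $R\Gamma(p_1^{-1}U',p_2^*L)$, which is zero. By Mayer--Vietoris, $R\Gamma(U,L)\simeq R\Gamma(U\cap Y_m(\lambda,j),L)$. Apply this to $-\lambda$ and use Poincar\'e duality.
\end{proof}

\section{Components of the quadratic model}
For a vector bundle $\cV$ on $X_C$ with positive slopes, we write $V$ for its Banach--Colmez space of sections. It is connected. A quadratic or bilinear form on the fibre of $\cV$ at $\infty$ defines a function on $V$ or on $V\times V$. For a function $f$, we write $f\equiv0$ if $\cL(f)$ is trivial.

\subsection{Dimension one}
Let $\cV=\cO(1/n)$. Then $V$ is the universal cover of a one-dimensional formal group, and its tilt is the perfection of the open unit disc over $C^\flat$. The closed disc $\Lambda_\rho$ of radius $\rho<1$ is a subgroup, whose reduction is the perfection of $\Ga$. We write $\Lambda_\rho^\circ$ for the open disc. Let $Q$ be a quadratic form on the fibre at $\infty$, with polar form $\beta$. The polarization of $\cL(Q)$ is $\cL(\beta)$.

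\begin{proposition}\label{one}
Suppose that $\beta\not\equiv0$. There are a disc $\Lambda=\Lambda_\rho$ and a locally finite union $\Sigma$ of cosets $v+\Lambda$, $v\in V(C)$, with the following properties.
\\1. On each coset in $\Sigma$, the sheaf $\cL(Q)$ has good and Gaussian reduction.
\\2. For every geometric point $v$, the sheaf $\cL(Q(v+z))$ on $\Lambda^\circ$ is multiplicative. It is trivial if and only if $v$ lies in the closure of $\Sigma$.
\end{proposition}
\begin{proof}
Tilting and perfection do not change finite \'etale covers, so we may work on the ordinary disc over $C^\flat$. We may also replace $v$ by its rank one generalization.

The sheaf $\cL(\beta)$ is nontrivial on some $\Lambda_{\rho'}^2$. Choose $\rho\leq\rho'$ so that the largest of its monomials in Lemma \ref{mono} has norm $1$ on $\Lambda_\rho^2$. Then $\cL(\beta)$ has good nontrivial reduction on $\Lambda^2$, and is trivial on $(\Lambda^\circ)^2$. This gives the multiplicativity in 2.

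Suppose that $\cL(Q)$ is trivial on $v+\Lambda^\circ$. By Lemma \ref{mono} it has good reduction on $v+\Lambda$. So it is trivial on every residue class of that coset. The polarization of the reduction is the reduction of $\cL(\beta)$, so the reduction is Gaussian.

The cyclic cover of $\Ga$ defined by a Gaussian sheaf has positive genus. Otherwise it would be an affine line on which the Galois group acts by translations, and the sheaf would be multiplicative. Now consider the finite cover trivializing $\cL(Q)$ on a given closed disc. By the semistable reduction theorem it has finitely many Berkovich points of positive genus, and extension of the base field creates no new ones. Hence that disc contains only finitely many cosets $v+\Lambda$ as above, and they are defined over $C$. Let $\Sigma$ be their union.
\end{proof}

\subsection{Diagonalization}
We use the theorem of Le Bras \cite{LB}. Banach--Colmez spaces form an abelian category, equivalent to the category of complexes on $X_C$ with cohomology in degrees $-1$ and $0$, of slopes $<0$ and $\geq0$ respectively. The dimension is the degree. It is additive, and the objects of dimension $0$ are the $\Q_p^r$.

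A linear form $f$ on the fibre of $\cV$ at $\infty$ pulls back $0\to\cO\to\cO(\infty)\to C\to0$ to a class in $V^\vee:=H^1(X_C,\cV^\vee)$. This class vanishes if and only if $f\equiv0$ on $V$. Indeed, a nonsplit extension of $\cV$ by $\cO$ has positive slopes, so its space of sections is connected.

A bilinear form $\beta$ on $V_1\times V_2$ thus gives a morphism $V_2\to V_1^\vee$. It vanishes if and only if $\beta\equiv0$, because a trivialization along $V_1$ normalized at $0$ is unique. Call a symmetric form on $V$ \emph{nondegenerate} if the kernel of $V\to V^\vee$ has dimension $0$.

\begin{proposition}\label{diag}
Let $\beta$ be a nondegenerate symmetric form on $V$, where $\cV$ has degree $d$. There is a map $\bigoplus_{i=1}^d\cO(1/n_i)\to\cV$ such that $\prod V_i\to V$ is surjective with kernel $\Q_p^r$ for some $r$, and such that $\beta\equiv0$ on $V_i\times V_j$ exactly when $i\neq j$.
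\end{proposition}
\begin{proof}
Let $d\geq1$. Choose $n\geq2$ such that $1/(n-1)$ is at most the least slope of $\cV$, and put $\cV_1=\cO(1/n)$. There is an exact sequence $0\to\cO\to\cV_1\to\cO(1/(n-1))\to0$, and $\mathrm{Ext}^1(\cO(1/(n-1)),\cV)=0$. So every section of $\cV$ factors through a map $\cV_1\to\cV$. Since $\beta\not\equiv0$, there are $f,f':\cV_1\to\cV$ such that $b(z,z')=\beta(fz,f'z')\not\equiv0$.

We claim that $\beta(f_1z,f_1z')\not\equiv0$ for some $f_1:\cV_1\to\cV$. Suppose not. Taking $f_1=f\sigma+f'$ with $\sigma\in\mathrm{End}(\cV_1)$, we get $b(\sigma z,z')+b(\sigma z',z)\equiv0$. Together with the case $\sigma=1$, this gives $b(\sigma z,z')\equiv b(z,\sigma z')$. Hence $b((\sigma\sigma'-\sigma'\sigma)z,z')\equiv0$ for all $\sigma,\sigma'$. But $\mathrm{End}(\cV_1)$ is a noncommutative division algebra, so $b\equiv0$. This is a contradiction.

For such an $f_1$, the composite $V_1\to V\to V_1^\vee$ is nonzero. Its image is connected, so it has dimension $1$. The kernel of $V\to V_1^\vee$ therefore has dimension $d-1$. Being a subobject of $\cV$, it is a vector bundle with slopes $\geq0$. Let $\cV'$ be its part of positive slopes. The map $V_1\times V'\to V$ has kernel and cokernel of dimension $0$. The cokernel vanishes because $V$ is connected. The map $V^\vee\to V_1^\vee\times V'^\vee$ has kernel of dimension $0$, so $\beta$ is nondegenerate on $V'$. We conclude by induction.
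\end{proof}

\subsection{The model at a CM point}
Let $\lambda\in\fL$ be regular elliptic with stabilizer $T$. Let $\nu$ be a cocharacter of $T$ conjugate to $\mu$. From now on $\n$ and $\n^-$ are the weight spaces of $\nu$. The form $\lambda$ vanishes on all root spaces, and $\lambda([\ ,\ ])$ pairs $\n$ and $\n^-$ perfectly.

Let $\h\subset\g$ be the $\Q_p$-subspace spanned by the Galois conjugates of $\n$, and put $\h_0=\h\cap\g_0$. Since $T$ is elliptic, every Galois orbit of roots has sum zero. Hence $\h_{\ov\Q_p}$ also contains $\n^-$. Put
$$V=\{v\in\h\otimes\U:\res(v)\in\n\},\qquad u(v)=\res(v).$$
The $\n^-$-component of $v\in\h\otimes B_{\rm dR}$ has no pole. Let $a(v)\in\n^-$ be its value at $\infty$.

The space $V$ comes from a bundle $\cV$ of degree $d$, with $\h\otimes\cO\subset\cV\subset\h\otimes\cO(\infty)$. A map $\cV\to\cO$ is a linear form on $\h$ vanishing on $\n$, hence is zero. So $\cV$ has positive slopes. The kernel of $a$ on $\cV$ is the bundle associated with $\h$ and with the $T$-bundle defined by $\nu(\xi)^{-1}$. Its slopes are zero, because $T$ is elliptic. So $a:V\to\n^-$ is a torsor under a finite-dimensional $\Q_p$-vector space.

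The group $\cG=V/\h_0$ is \'etale over $\n$ through $u$. By \cite[Theorem B and Section 5]{SW1}, it is the generic fibre of a connected $p$-divisible group over $\cO_C$, with universal cover $V$. In particular it is an open polydisc. Put
$$Q(v)=\tfrac12\lambda([u(v),a(v)]).$$
The sheaf $\cL(Q)$ comes from the torsor of pairs $(v,w)\in V\times\U/\Z_p$ with $\res(w)=Q(v)$. We let $\kappa\in\h_0$ act by
\begin{equation}\label{desc}
(v,w)\mapsto\bigl(v+\kappa,\ w+\tfrac12\lambda([v,\kappa])\bigr).
\end{equation}
This is an action because $\frac12\lambda(\g_0)\subset\Z_p$. It descends $\cL(Q)$ to a sheaf $\cQ$ on $\cG$.

For $v_0,v\in V$ we have $\lambda([v_0,v])\in\U$, and
$$Q(v_0+v)-Q(v)-Q(v_0)=\lambda([u(v),a(v_0)])+\res\bigl(\tfrac12\lambda([v_0,v])\bigr).$$
The last term is compatible with (\ref{desc}). So for a geometric point $v_0$ we have, on $\cG$,
\begin{equation}\label{trans}
\cQ(v_0+v)\simeq\cQ(v)\otimes\cL\bigl(\lambda([u(v),a(v_0)])\bigr).
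\end{equation}
The last factor is trivial on $V$ only if $\lambda([\,\cdot\,,a(v_0)])$ is the restriction to $\n$ of an element of $\mathrm{Hom}(\h,\Q_p)$. Such $v_0$ form a finite-dimensional $\Q_p$-vector space. Hence the polar form of $Q$ is nondegenerate.

\begin{proposition}\label{model}
There is an open affinoid subgroup $Z\subset\cG$ with good reduction $\Ga^d$ and with the following properties. Let $\cS$ be the set of $C$-rational cosets of $Z$ on which $\cQ$ has good reduction.
\\1. The set $\cS$ is nonempty and locally finite, and the reductions of $\cQ$ on its members are Gaussian.
\\2. Let $W_0\subset\cG$ be a quasi-compact open subgroup containing the closure of $Z$. Restriction induces an isomorphism
$$R\Gamma_c(W_0,\cQ)\simeq\bigoplus_{Z'\in\cS,\ Z'\subset W_0}R\Gamma(Z',\cQ).$$
\end{proposition}
\begin{proof}
Let $\tilde V=\prod V_i\to V$ be given by Proposition \ref{diag}. The pullback of $\cL(Q)$ is an exterior product. Proposition \ref{one} gives $\Lambda=\prod\Lambda_i$, $\Lambda^\circ=\prod\Lambda_i^\circ$ and $\Sigma=\prod\Sigma_i$. The kernel of $\tilde V\to\cG$ is an extension of $\h_0$ by $\Q_p^r$. It preserves $\Sigma$, by Proposition \ref{one}.2. Let $\Gamma$ and $\Gamma^\circ$ be its intersections with $\Lambda$ and $\Lambda^\circ$. They are pro-$p$ groups, and $\Gamma/\Gamma^\circ$ is finite. Put $Z=\Lambda/\Gamma$ and $H=\Lambda^\circ/\Gamma^\circ$. These are open subgroups of $\cG$.

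We first determine the reduction of $Z$. Choose a closed polydisc in $\cG$ containing $Z$. Its preimage in $V$ is an affinoid perfectoid pro-finite-\'etale cover. Over this cover, $\tilde V$ is a disjoint union of torsors under a lattice in $\Q_p^r$, and $\Lambda$ is a rational subset of one of them. By \cite[Lemmas 4.5 and 4.6]{S1}, $\Lambda/\Gamma'$ is an affinoid for small open $\Gamma'\subset\Gamma$, and $\cO^+(\Lambda)$ is the completed union of the $\cO^+(\Lambda/\Gamma')$. Thus $Z$ is a finite quotient of an affinoid, so it is affinoid. Moreover $\ov\Lambda\to\ov Z$ is surjective, and its fibres are the orbits of $\Gamma/\Gamma^\circ$. Reduction commutes with products over $C$, so $\ov Z$ is a reduced algebraic group, hence smooth. It is connected, commutative, affine and killed by $p$. Therefore $\ov Z\simeq\Ga^d$. The residue class of $0$ is $H$, which is thus an open polydisc.

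Let $Z'$ be the image of a coset in $\Sigma$. The group $\Gamma^\circ$ acts on the reduction of $\cL(Q)$ on that coset through a character. If the character is trivial, the reduction descends to a Gaussian sheaf on $\ov{Z'}$, whose lift is $\cQ|_{Z'}$. If it is nontrivial, then for every $v$ in the closure of $Z'$ the complex $R\Gamma_c(v+H,\cQ)$ is a nontrivial isotypic part of $R\Gamma_c(\Lambda^\circ)$. It vanishes, since translations act trivially on $R\Gamma_c(\Lambda^\circ)$. If instead $v$ has a lift $\tilde v$ outside the closure of $\Sigma$, then $R\Gamma_c(v+H,\cQ)$ is a direct summand of $R\Gamma_c(\tilde v+\Lambda^\circ,\cL(Q))$. This vanishes by Lemma \ref{char}.

On a coset of good reduction, $\cQ$ is trivial on each $v+H$ and so is not acyclic there. Hence $\cS$ consists exactly of the $Z'$ above whose character is trivial. It is locally finite, and
\begin{equation}\label{acyc}
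R\Gamma_c(v+H,\cQ)=0\quad\text{for all geometric points $v$ outside the closure of }\textstyle\bigcup\cS.
\end{equation}

Let $U\subset W_0$ be the complement of this closure. It is stable under $H$. Pull $\cQ$ back by the addition map $U\times H\to U$. The compactly supported cohomology of the pullback vanishes by (\ref{acyc}). It is also $R\Gamma_c(U,\cQ)(-d)[-2d]$. So $R\Gamma_c(U,\cQ)=0$. The closures of the cosets $Z'\subset W_0$ in $\cS$ are disjoint, proper over $C$ and contained in $W_0$. Each has the same cohomology as $Z'$. This proves 2.

Finally, consider $\cQ(v)\otimes\cL(\lambda([u(v),a]))$ on $H\times\n^-$. By Lemma \ref{char}, its direct image with compact supports on $H$ is supported on the discrete set $u=0$, and it is nonzero there. So its direct image on $\n^-$ has a nonzero stalk, at some point $a(v_0)$. By (\ref{trans}), $R\Gamma_c(v_0+H,\cQ)\neq0$. Hence $\cS$ is nonempty, by (\ref{acyc}).
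\end{proof}

\section{New components in the reduction of $Y_m$}
\subsection{Neighborhoods of CM points}
We keep the notation of subsection 4.3 and consider the local case. The cocharacter $\nu$ defines a $T$-fixed point $x_\nu\in\Fl$. The corresponding $G$-bundle is induced from the elliptic torus $T$, so it is basic. Choose $y_\nu\in M_\infty(C)$ over $x_\nu$.

\begin{proposition}\label{chart}
Let $W\subset V$ be a quasi-compact open subgroup containing $\h_0$. For large $m$ there is an open immersion $j_m:W/\h_0\to M_m$ with $j_m^*L\simeq\cQ$. The point $j_m(v)$ has a lift to $M_\infty$ with Hodge--Tate period $\exp(-p^ma(v)+O(p^{-2m}))x_\nu$.
\end{proposition}
\begin{proof}
Cover $W$ by one strictly totally disconnected space, with universal point $v$. The implied constants below depend on choices made on this space, and not on $m$. Lift $u(v)$ to $u^+\in\n\otimes B^+$, and choose $\tilde u\in\h\otimes\cA$ congruent to $u^+$ modulo $\xi^{3e}$. Then $v=\tilde u/\xi+\alpha_1$ with $\alpha_1\in\h\otimes\cA$, and the $\n^-$-component of $\theta(\alpha_1)$ is $a(v)$.

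Lemma \ref{triv} gives $g_1=1+O(p^{-m})$ in $\cT(p^mu^+)$. By (\ref{bch}) and Lemma \ref{split}, $\log g_1-p^mv$ is within $O(p^{-2m})$ of a $\g$-valued function. Multiplying $g_1$ by the exponential of minus this function, we get $g\in\cT(p^mu^+)$ with
\begin{equation}\label{norm}
\|\log g-p^mv\|\leq p^{c'-2m}
\end{equation}
for a constant $c'$. Such $g$ form a $K_{2m-c'}$-torsor over $W$. For $\kappa\in\h_0$ and $c'$ large, $g\exp(p^m\kappa)$ satisfies (\ref{norm}) for $v+\kappa$. So $j_m(v)=y_\nu gK_m$ is defined on $W/\h_0$.

The composite of $j_m$ with the \'etale period map $M_m\to\Fl'$ is $p^mu$ in the chart at $y_\nu$. So $j_m$ is \'etale. If $j_m(v)=j_m(v')$ for geometric points $v,v'$, then $v'-v\in\h$, and (\ref{norm}) gives $\|v'-v\|\leq1$. So $j_m$ is injective, and is an open immersion.

In (\ref{bch}) we now have $\alpha=p^m\alpha_1+O(p^{-2m})$. As in (\ref{move}), $\pi(y_\nu g)=\exp(-\theta(\alpha))x_\nu$, which gives the formula for the period. Since $\lambda(\h)=0$, we also get
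$$p^{-2m}\lambda(\log g)\in\frac{\lambda([\tilde u,\alpha_1])}{2\xi}+\cA+O(p^{-m}).$$
By Lemma \ref{split}, the left side is within $1$ of an element $w\in\U$ with $\res(w)=Q(v)$, unique modulo $\Z_p$. Replacing $g$ by $gk$ with $k\in K_{2m-c'}$ adds $p^{-2m}\lambda(\log k)$ to $w$. So the pullback of $L$ to $W$ is $\cL(Q)$. Replacing $(v,g)$ by $(v+\kappa,g\exp(p^m\kappa))$ adds $\frac12\lambda([v,\kappa])$ to $w$, while $\chi_{\lambda,m}(\exp(p^m\kappa))=1$. So the descent datum is (\ref{desc}).
\end{proof}

\subsection{The main theorem}
As usual, $H_c^i(Y_m,L)$ with coefficients in $\fo$ is the direct limit, over quasi-compact open subsets, of the inverse limits of the groups with coefficients in $\fo/\ell^r$.

\begin{theorem}\label{main}
Let $p$ be any prime, and let $\{Y_m\}$ be a local or global tower as in subsection 2.2. Let $\Omega\subset\fL$ be a compact set of regular elliptic elements. There is $m_0$ such that, for all $m\geq m_0$ and $\lambda\in\Omega$, the space $Y_m$ contains a nonempty locally finite family $\mathcal Z$ of disjoint open affinoids with the following properties.
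\\1. Each $Z\in\mathcal Z$ has good reduction $\ov Z\simeq\Ga^d$, and $L_{\lambda,m}|_Z$ has good and Gaussian reduction $\ov L$. As $m$ and $\lambda$ vary, the pairs $(Z,L_{\lambda,m}|_Z)$ fall into finitely many isomorphism classes.
\\2. With coefficients in $\fo$ or $\fo/\ell^r$, we have $H^i_c(Y_m,L_{\lambda,m})=0$ for $i\neq d$, and restriction induces an isomorphism of free modules
$$H^d_c(Y_m,L_{\lambda,m})\simeq\bigoplus_{Z\in\mathcal Z}H^d(\ov Z,\ov L).$$
3. In the local case, $G_b(\Q_p)$ permutes $\mathcal Z$ with finitely many orbits and compact open stabilizers. So the module in 2 is a finite sum of compact inductions of modules $H^d(\ov Z,\ov L)$.
\end{theorem}
\begin{proof}
We first treat the local case and one element $\lambda$, with stabilizer $T$.

\emph{The critical locus.} Identify $\lambda$ with a regular semisimple element of $\g$ by an invariant form. It vanishes on the nilradical of a parabolic subalgebra exactly when it lies in that subalgebra. So the zeros of $\lambda$ on $\Fl$ are the finitely many points $x_\nu$. For $a\in\n^-$ and $u\in\n$ we have $\lambda(\Ad(\exp a)u)=\lambda([a,u])$. Let $\mathfrak a_\nu\subset\n^-$ be the closed polydisc dual to $\n\cap M_N(\cO^+)$ under this pairing. By quasi-compactness of $\Fl$, for fixed $c$ and large $m$ we have
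$$\Fl(\lambda,m-c)=\coprod_\nu D_\nu,\qquad D_\nu=\exp(p^{m-c}\mathfrak a_\nu)x_\nu .$$
Thus $M_m(\lambda,m-c)$ is the disjoint union of the spaces $M_\nu=\pi^{-1}(D_\nu)/K_m$.

\emph{Its connected components.} A torsor under a finite-dimensional $\Q_p$-vector space over an affinoid is induced from a lattice. So $a^{-1}(p^{-c}\mathfrak a_\nu)\subset V$ is an increasing union of quasi-compact open and closed subgroups. Take $c\geq c_1$ large. For each $\nu$ choose such a subgroup $W\supset\h_0$, so that $W_0=W/\h_0$ contains a member of $\cS$ and the closure of the group $Z$ of Proposition \ref{model}.

Apply Proposition \ref{chart} to a quasi-compact open subgroup $W'$ containing the closure of $W$. For large $m$, a point $v\in W'$ maps to $M_\nu$ exactly when $a(v)\in p^{-c}\mathfrak a_\nu$. The closure of $W_0$ is proper over $C$, so its image in $M_m$ is closed. It follows that $j_m(W_0)$ is open and closed in $M_\nu$.

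For large $m$, the $G_b(\Q_p)$-torsor $\pi^{-1}(D_\nu)\to D_\nu$ is induced from a compact open subgroup. Since $D_\nu$ is connected, every nonempty open and closed subset of $\pi^{-1}(D_\nu)$ meets the fibre over $x_\nu$. So $G_b(\Q_p)$ is transitive on the connected components of $M_\nu$, and each of them is a translate of a component of $j_m(W_0)$. The preimage of a component meets the fibre over $x_\nu$ in a compact open subset. Hence its stabilizer is compact and open.

\emph{The affinoids.} Let $\sigma\in G_b(\Q_p)$, and suppose that $\sigma j_m(v_i)=j_m(v_i')$ for $i=1,2$, with $v_i,v_i'\in W$. For matrices as in (\ref{norm}) we have $g_1^{-1}g_2\in K_mg_1'^{-1}g_2'K_m$. Taking logarithms gives
$$(v_2-v_1)-(v_2'-v_1')\in\h_0+O(p^{-m}).$$
Elements of $V$ of small norm map into $Z$. Indeed, by Lemma \ref{split}, the lifts of norm at most $1$ define a section of $u:\cG\to\n$ through $0$ over a small ball. So for large $m$, the stabilizer of a component of $j_m(W_0)$ permutes the cosets of $Z$ in that component. It preserves $L$, so it permutes those on which $L$ has good reduction.

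Let $\mathcal Z$ consist of the $G_b(\Q_p)$-translates of the $j_m(Z')$, for all $\nu$ and all $Z'\in\cS$ contained in $W_0$. By what we have just shown, these affinoids are disjoint, and each component of $M_\nu$ contains finitely many of them. Assertions 1 and 3 follow from Propositions \ref{model} and \ref{chart}.

\emph{The cohomology.} With coefficients in $\fo/\ell^r$, assertion 2 follows from Theorem \ref{loc}, Proposition \ref{model}.2 and Lemma \ref{gauss}. For coefficients in $\fo$, apply Theorem \ref{loc} to the saturated quasi-compact open subsets, which exhaust $M_m$. Passing to the limits gives $H_c^i(M_m,L)=\bigoplus_\nu H^i_c(M_\nu,L)$. The components of $M_\nu$ are quasi-compact, and on each of them we pass to the limit over $r$.

\emph{Uniformity.} Every element of $\fL$ close to $\lambda$ is conjugate under $K_1$ to a $T$-invariant element $\lambda'$ close to $\lambda$. The maps $j_m$ and the polydiscs $D_\nu$ are the same for $\lambda'$ as for $\lambda$, and the estimates are uniform. The sheaf $\cQ|_{W_0}$ is also the same, because the torsor attached to $\lambda'-\lambda$ is trivialized $\h_0$-equivariantly by the $w$ of norm at most $1$. We conclude by compactness of $\Omega$.

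\emph{The global case.} The $D_\nu$ lie in the basic locus. A discrete torsion-free group $\Xi$ meets every compact subgroup trivially. So $Y_m(\lambda,m-c)$ is a finite disjoint union of copies of components of the $M_\nu$. Theorem \ref{loc} completes the proof.
\end{proof}

The preimage of $Z\in\mathcal Z$ in $Y_\infty/\ker\chi_{\lambda,m}$ is therefore a disjoint union of affinoids with good reduction. Each reduces to the cyclic cover of $\Ga^d$ that trivializes $\ov L$. For odd $p$ this is a variety (\ref{eqn}), by Lemma \ref{gauss}.

\subsection{Genus calculation}
Give $\fL$ the Haar measure of total mass $1$. The regular elliptic elements form a nonempty open subset. Let $\varepsilon(G)>0$ be its measure. If $G$ is anisotropic modulo its center, every regular semisimple element is elliptic, so $\varepsilon(G)=1$. We write $\mathrm{Eu}$ for the Euler characteristic.

\begin{corollary}\label{genus}
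In the global case, the affinoids of Theorem \ref{main} account for a direct summand of $H^d(Y_{2m-1},\fo)$ of rank $(\varepsilon(G)+o(1))\,|\mathrm{Eu}(Y_{2m-1})|$. If $G$ is anisotropic modulo its center, the ratio of this rank to the sum of all Betti numbers of $Y_{2m-1}$ tends to $1$.
\end{corollary}
\begin{proof}
We compare with Betti cohomology. Every $L_{\lambda,m}$ has Euler characteristic $\mathrm{Eu}(Y_m)$. So $H^d(Y_m,L_{\lambda,m})$ has rank $|\mathrm{Eu}(Y_m)|$ whenever Theorem \ref{main} applies, and this rank is nonzero. Let $\Omega$ be compact and open. For large $m$, the sum over the classes of $\Omega$ modulo $p^{m-1}\fL$ has rank $\mathrm{vol}(\Omega)\,|\mathrm{Eu}(Y_{2m-1})|$. Now let $\Omega$ exhaust the regular elliptic set.

For the last assertion, lift a triangulation of $Y_2$ to $Y_m$. This bounds the total rank of $H^*(Y_m,L_{\lambda,m})$ by a constant multiple of $|\mathrm{Eu}(Y_m)|$, for every $\lambda$. So the other characters contribute $O((1-\mathrm{vol}(\Omega))\,|\mathrm{Eu}(Y_{2m-1})|)$.
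\end{proof}

\begin{corollary}\label{drin}
Let $D$ be a central division algebra of prime degree over a finite extension $F$ of $\Q_p$, and let $G=\mathrm{Res}_{F/\Q_p}D^\times$, as for Drinfeld's tower. Apart from the twists of finitely many representations, every irreducible smooth representation of $D^\times$ has a twist containing a character $\chi_{\lambda,m}$ to which Theorem \ref{main} applies.
\end{corollary}
\begin{proof}
Embed $G$ through its action on the lattice $\cO_D$, so that $K_m=1+p^m\cO_D$ is normal in $D^\times$. Identify $\g^*$ with $D$ by the trace form. Every element of $D\setminus F$ is regular elliptic. So the theorem applies to the compact set $\Omega=\fL\setminus(F+p^2\fL)$.

Let $\tau$ be irreducible, and let $n_0$ be the least integer such that $\tau$ is trivial on $K_{n_0}$. Twist $\tau$ so that $n_0$ is minimal. There are finitely many twist classes with $n_0$ bounded, so assume that $n_0$ is large. Put $m=\lfloor n_0/2\rfloor+1$. Then $\tau$ contains some $\chi_{\lambda,m}$. Suppose that $\lambda\in\lambda_0+p^2\fL$ with $\lambda_0\in F$. The character $\chi_{\lambda_0,m}$ factors through the reduced norm, so it extends to $D^\times$. After twisting by its inverse, $\tau$ is trivial on $K_{2m-3}$. Since $2m-3<n_0$, this contradicts minimality. Hence $\lambda\in\Omega$.
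\end{proof}

\begin{remark}
For regular $\lambda$ that are not elliptic, Theorem \ref{loc} still confines the cohomology to small neighborhoods of finitely many fibres of $\pi$. By \cite{CS,D1}, such fibres are described by Igusa varieties. We have not computed the reductions there.
\end{remark}

\end{document}
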